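\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title{\bf\Large Sharp Scales of Affine Approximation of Lipschitz Maps\\
via Sparse Bad Sets
\footnotetext{2020 {\it Mathematics Subject Classification}.
Primary 46B85; Secondary 26B05, 42B25, 46G05.
\endgraf {\it Key words and phrases.} quantitative differentiation,
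affine approximation, Lipschitz map, heat semigroup, second difference,
uniformly convex space.}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-1.2cm}

\begin{center}
\begin{minipage}{13cm}
{\small {\bf Abstract}\quad
Let $X$ be an $n$-dimensional normed space and $Y$ a uniformly convex
Banach space. Let $r^{X\to Y}(\e)$ be the largest radius $r$ such that
every $1$-Lipschitz map from the unit ball of $X$ to $Y$ is within $\e t$
of an affine map on some ball of radius $t\ge r$. Estimating this radius
is the quantitative differentiation problem of Bates, Johnson,
Lindenstrauss, Preiss and Schechtman. Hyt\"onen and Naor proved that
$r^{X\to Y}(\e)\ge\exp(-\e^{-Cn})$. We show that this doubly exponential
bound is sharp, already for Hilbert spaces:
$$\log\log\frac1{r^{\ell_2^n\to\ell_2}(\e)}\sim n\log\frac1\e$$
uniformly for all $n\in\mathbb N$ and all $\e$ below an absolute constant.
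We also find the exact exponent in each fixed dimension. If $Y$ is
infinite-dimensional, with modulus of convexity of power type $q\le n$,
then $\log(1/r^{X\to Y}(\e))$ equals $\e^{-n}$ up to powers of
$\log(1/\e)$ as $\e\to0$. The examples bend substantially only on a very
sparse set of positions and scales, whose hyperbolic neighborhood
nevertheless fills a whole slab. A correcting vector field and a
log-determinant potential keep them Lipschitz.}
\end{minipage}
\end{center}

\tableofcontents

\section{Introduction}

Let $X$ be an $n$-dimensional real normed space with closed unit ball
$B_X$, and let $Y$ be a real Banach space. For $\e\in(0,1)$, the
\emph{modulus of affine approximability} $r^{X\to Y}(\e)$ is the supremum
of all $r\in(0,1]$ with the following property: for every $1$-Lipschitz map
$f:B_X\to Y$ there are a ball $x+tB_X\subset B_X$ with $t\ge r$ and an
affine map $\Lambda:X\to Y$ such that
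\begin{equation}\label{eq:approx}
\sup_{z\in x+tB_X}\|f(z)-\Lambda(z)\|_Y\le\e t.
\end{equation}
The supremum of the empty set is taken to be $0$. A differentiability
theorem gives \eqref{eq:approx} on a ball whose radius depends on $f$,
whereas $r^{X\to Y}(\e)$ bounds the radius for all $f$ at once.

In 1999, Bates, Johnson, Lindenstrauss, Preiss and Schechtman
\cite{bjlps} proved that $r^{X\to Y}(\e)>0$ for all $\e$ if and only if
$Y$ has an equivalent uniformly convex norm, and they applied affine
approximation to nonlinear quotient maps. Li and Naor \cite{ln} obtained an
explicit lower bound of the form $\exp(-(n/\e)^{Cn})$. They also showed
that such bounds imply Bourgain's discretization theorem \cite{bo} for
uniformly convex targets. Hyt\"onen, Li and Naor \cite{hln} improved the
estimate for UMD targets, and the best general result is the following
theorem, whose proof uses the heat semigroup.

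\begin{letterthm}[\cite{hn}]\label{thm:A}
If $Y$ has an equivalent uniformly convex norm, then there is a constant
$C_Y\in(0,\infty)$ such that, for every $n$-dimensional normed space $X$
and every $\e\in(0,1/2]$,
$$r^{X\to Y}(\e)\ge\exp\left(-\e^{-C_Yn}\right).$$
\end{letterthm}

The articles \cite{ln,hln,hn} leave the true size of $r^{X\to Y}(\e)$
open, even for $X=\ell_2^n$ and $Y=\ell_2$. The earlier examples known to
us are direct sums of oscillating functions of one variable (see
\cite{ln,hln}). For them, $\log(1/r)$ is only polynomial in $n$ and
$1/\e$. Two questions arise. Does $r^{\ell_2^n\to\ell_2}(\e)$ really decay
doubly exponentially in $n$ for a fixed $\e$? In a fixed dimension, which
power of $1/\e$ governs $\log(1/r^{X\to Y}(\e))$? The purpose of this
article is to answer both.

One of our estimates is related to the work of Dai, Saksman, Yang, Yuan and Zhang
\cite{dsyyz} on distances in Lipschitz spaces, which develops an idea of
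Saksman and Soler i Gibert \cite{ss}. They attach two ``bad'' subsets of
the upper half-space to a function. On the first a finite difference is
large, and on the second a derivative of a fractional heat extension is
large. The central step is that, after a change of threshold, each set lies
in a hyperbolic neighborhood of the other. In that problem it only matters
whether a bad set has finite size, so the cost of passing to a neighborhood
plays no role.

For affine approximation this cost determines the answer. Roughly, a point
of the second set at height $\e t$ can spoil \eqref{eq:approx} on every
ball of radius $t$ that contains it, and this enlarges the bad set by the
factor $\e^{-n}$. Following this factor through the comparison of
\cite{dsyyz} gives our lower bound for $r^{X\to Y}(\e)$ in a fixed
dimension. In our examples, we make
the second set as sparse as possible, subject to its neighborhood
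filling a slab. The main difficulty is to do this with a Lipschitz map.

Section \ref{sec:summary} states the results on $r^{X\to Y}(\e)$, and
Section \ref{sec:frame} states the three theorems on bad sets from which
they follow. Section \ref{sec:prelim} contains elementary lemmas, and
Section \ref{sec:heat} the heat semigroup estimate. In Section
\ref{sec:main} the two constructions are reduced to Propositions
\ref{prop:high} and \ref{prop:fixed}. Both propositions rest on the local
computation of Section \ref{sec:local} and are proved in Sections
\ref{sec:high} and \ref{sec:fixed}. Section \ref{sec:appl} returns to
normed spaces.

We use the following notation. The Euclidean norm is $|\cdot|$, and
$B(x,t)$ is a closed Euclidean ball. For a matrix, $\|\cdot\|$,
$\|\cdot\|_1$ and $\|\cdot\|_2$ are the operator, trace and
Hilbert--Schmidt norms. Inequalities between symmetric matrices are
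inequalities between quadratic forms, and $I$ is the identity. We put
$\|D^2b\|:=\sup_{|h|=|k|=1}|D^2b(h,k)|$ and
$$\Delta_h^2f(z):=f(z+h)-2f(z)+f(z-h).$$
The letter $C$ denotes positive constants whose dependence is specified in
each section. An \emph{absolute} constant does not depend on $n$ or on any
other parameter. We write $A\sim B$ if $A/B$ lies between two positive
constants.

\section{Summary of main results}\label{sec:summary}

The first result is uniform in the dimension.

\begin{theorem}\label{thm:1}
There are absolute constants $c,\e_0\in(0,1)$ such that, for every
$n\in\mathbb N$ and every infinite-dimensional Banach space $Y$,
$$r^{X\to Y}(\e)\le\exp\left(-\e^{-cn}\right)$$
in each of the following cases:
\begin{itemize}
\item[\rm(i)] $X=\ell_p^n$ with $p\in[2,\infty]$, and $\e\in(0,\e_0]$;
\item[\rm(ii)] $X$ is any $n$-dimensional normed space, and
$\e\in(0,\e_0/n]$.
\end{itemize}
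\end{theorem}

Thus, for every infinite-dimensional uniformly convex target, only the
constant $C_Y$ in Theorem \ref{thm:A} can be improved. In particular,
$$\log\log\frac1{r^{\ell_2^n\to\ell_2}(\e)}\sim n\log\frac1\e,
\qquad n\in\mathbb N,\ \e\in(0,\e_0],$$
with absolute constants.

We say that $Y$ has \emph{convexity of power type} $q\in[2,\infty)$ if it
has an equivalent norm whose modulus of convexity at $\tau$ is at least a
constant multiple of $\tau^q$. Hilbert spaces have power type $2$, and by
Pisier's theorem \cite{pi} every uniformly convex space has some power
type. The second result shows that the exponent is exactly the dimension
once $n\ge q$.

\begin{theorem}\label{thm:2}
Let $Y$ be infinite-dimensional with convexity of power type $q$, and let
$X$ have dimension $n\ge q$. There is $C=C(X,Y)$ such that, for all
sufficiently small $\e$,
$$\e^{-n}\left(\log\frac1\e\right)^{-3n}
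\le\log\frac1{r^{X\to Y}(\e)}\le
\begin{cases}
C\e^{-n}&\text{if }n>q,\\[1mm]
C\e^{-n}\left(\log\frac1\e\right)^{n}&\text{if }n=q.
\end{cases}$$
\end{theorem}

The main content of Theorem \ref{thm:2} is the first inequality. For
Euclidean targets, the second can also be deduced from Dorronsoro's theorem
\cite{do}, with an arbitrarily small loss in the exponent.

Let us explain the constructions. Sparse bumps are a familiar way of making
uniform errors much larger than mean errors; they occur in the example of
Jones and Fang \cite{fa}. Here \emph{every} ball must meet a bump,
including the balls inside earlier bumps. Some points therefore lie in a
bump of every generation, and a plain superposition loses the Lipschitz
bound after a number of generations polynomial in $n$ and $1/\e$. We avoid
this in two steps.
\begin{itemize}
\item Each bump is round for the metric $I-Df^TDf$. It is thus very long in
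the directions in which $f$ has almost reached its Lipschitz constant.
\item Each bump comes with a tangential correction, which shortens the map
near the bump and stretches it very slightly on a much larger region. The
cost of the bump, measured by a potential, is thereby spread out until it
is small at every point.
\end{itemize}
Adding normal perturbations to a short map at decreasing scales goes back
to Nash \cite{na}. The log-determinant barrier and its ellipsoids are
borrowed from the theory of self-concordance \cite{nn}, and the use of a
barrier to control eigenvalues under repeated updates is in the spirit of
\cite{bss}. Vector fields with controlled divergence also appear in the
differentiability examples of Preiss and Ti\v ser \cite{pt}.

\begin{remark}
The constant $\e_0$ is small, and we do not treat specific values such as
$\e=1/4$. We also do not determine the behavior of
$r^{\ell_1^n\to\ell_2}(\e)$ for fixed $\e$ and large $n$. Theorem
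\ref{thm:1} limits the approach to Bourgain's discretization theorem
through $r^{X\to Y}$, but it does not show that the latter theorem is
sharp.
\end{remark}

\section{Framework and general results}\label{sec:frame}

For a Lipschitz map $f:\R^n\to Y$ and $(x,t)\in\R^n\times(0,\infty)$, let
\begin{align*}
\beta_f(x,t)&:=t^{-1}\inf_{\Lambda\ \mathrm{affine}}\
\sup_{z\in B(x,t)}\|f(z)-\Lambda(z)\|_Y,\\
\Omega_f(x,t)&:=t^{-1}\sup\left\{\|\Delta_h^2f(z)\|_Y:\
z\pm h\in B(x,t)\right\}.
\end{align*}
Second differences annihilate affine maps, so $\Omega_f\le4\beta_f$. Define
the bad sets
$$\mathcal B(f,\e):=\{(x,t):\beta_f(x,t)>\e\},\qquad
S(f,\e):=\{(x,t):\Omega_f(x,t)>\e\}.$$
Then $S(f,4\e)\subset\mathcal B(f,\e)$. We measure these sets by
$d\mu:=dx\,dt/t$.

\begin{theorem}\label{thm:pack}
Let $Y$ have convexity of power type $q$, and let $f:\R^n\to Y$ be
$3$-Lipschitz and supported in $B(0,2)$. There is $C=C(n,Y)$ such that,
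for every $\e\in(0,1/2]$,
$$\mu(\mathcal B(f,\e))\le
\begin{cases}
C\e^{-\max\{n,q\}}&\text{if }n\ne q,\\
C\e^{-n}(\log\frac1\e)^n&\text{if }n=q.
\end{cases}$$
\end{theorem}

The next two theorems produce bad sets that contain an entire slab.

\begin{theorem}\label{thm:high}
There is an absolute constant $\e_1\in(0,1)$ such that, for every
$n\in\mathbb N$ and $\e\in(0,\e_1]$, some smooth $1$-Lipschitz map
$f:\R^n\to\R^{n+1}$ satisfies
$$\R^n\times\left[\exp\left(-\e^{-n/120}\right),1\right]\subset S(f,\e).$$
\end{theorem}

\begin{theorem}\label{thm:fixed}
Let $n\ge2$. There is $c_n>0$ such that, for every sufficiently large
integer $R$, some smooth $1$-Lipschitz map $f$ from $\R^n$ to a
finite-dimensional Euclidean space satisfies
$$\R^n\times\left[\exp(-R^n),1\right]\subset
S\left(f,\,c_nR^{-1}(\log R)^{-5/2}\right).$$
\end{theorem}

Both constructions take place in the following class of maps. For
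$f\in C^\infty(\R^n,\R^{n+1})$, put
$$G_f:=Df^TDf,\qquad g_f:=I-G_f.$$
If $g_f(x)$ is positive definite, let
$|h|_x:=\langle g_f(x)h,h\rangle^{1/2}$. Note that $|h|_x\le|h|$. Given
$\delta\in(0,1/2]$, set $\sigma:=10\log(1/\delta)\ge1$ and define the
\emph{potential}
\begin{equation}\label{eq:Psi}
\Psi(G):=\tr G-\frac1\sigma\log\det(I-G),\qquad0\le G<I.
\end{equation}

\begin{definition}\label{def:adm}
Let $\delta\in(0,1/2]$ and $\Gamma,\rho\in(0,\infty)$. The class
$\cA(\rho)=\cA_{\delta,\Gamma}(\rho)$ consists of all
$f\in C^\infty(\R^n,\R^{n+1})$ such that, for all $x,h,k\in\R^n$,
\begin{itemize}
\item[(A1)] $g_f(x)\ge\delta I$;
\item[(A2)] $|D^2f(x)(h,k)|\le\rho^{-1}|h|_x|k|_x$ and
$|\langle\partial_hg_f(x)k,k\rangle|\le\rho^{-1}|h|_x|k|_x^2$;
\item[(A3)] $\Psi(G_f(x))\le\Gamma$.
\end{itemize}
For $\eta\in(0,1)$ and $\lambda\ge3$, an
\emph{$(\eta,\lambda)$-refinement} of $f\in\cA(\rho)$ is a map
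$$f^*=\sqrt{1-\delta}\,(f+v)\in\cA(\rho/\lambda)
\quad\text{with}\quad\sup_{\R^n}|v|\le\frac{\eta\rho}{100}.$$
\end{definition}

Every map in $\cA(\rho)$ is $1$-Lipschitz, and $0\in\cA(\rho)$.

\section{Preliminary results}\label{sec:prelim}

\begin{lemma}\label{lem:pot}
If $0\le G<I$, then $\tr G\le\Psi(G)$ and
\begin{align}
\Psi((1-\delta)G)&\le\tfrac{11}{10}\tr G,\label{eq:p1}\\
\Psi((1-\delta)G)&\le(1-\delta)\Psi(G),\label{eq:p2}\\
\Psi((1-\delta)G)&\le\Psi(G)-\frac1\sigma
\log\left(1+\frac{\delta\|G\|}{1-\|G\|}\right).\label{eq:p3}
\end{align}
\end{lemma}

\begin{proof}
The number $\Psi(G)$ is the sum of $\psi(t):=t-\sigma^{-1}\log(1-t)\ge t$
over the eigenvalues $t$ of $G$. The function $\psi$ is increasing and
convex, and $\psi(0)=0$. Hence
$\psi((1-\delta)t)\le t\psi(1-\delta)\le\frac{11}{10}t$ and
$\psi((1-\delta)t)\le(1-\delta)\psi(t)$. For \eqref{eq:p3}, keep only the
decrease of the logarithmic term at the largest eigenvalue.
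\end{proof}

The next lemma is the usual ellipsoid argument for self-concordant
barriers \cite{nn}.

\begin{lemma}\label{lem:freeze}
Let $f\in\cA(\rho)$, $a\in\R^n$, $g_0:=g_f(a)$ and $\kappa\in(0,1]$. If
$|x-a|_a\le\kappa\rho/10$, then
$$\left\|g_0^{-1/2}g_f(x)g_0^{-1/2}-I\right\|\le\kappa,\qquad
\left\|[Df(x)-Df(a)]g_0^{-1/2}\right\|\le\kappa.$$
\end{lemma}

\begin{proof}
Let $h:=x-a\ne0$ and $\ell(t):=|h|_{a+th}$. By (A2),
$|(\ell^2)'|\le\ell^3/\rho$, that is, $|(1/\ell)'|\le1/(2\rho)$. Thus
$\ell(t)\le\kappa\rho/5$ on $[0,1]$. Using (A2) again, we obtain
$|\frac{d}{dt}\log|k|_{a+th}^2|\le\kappa/5$ for every $k\ne0$. This gives
the first estimate, since $e^{\kappa/5}-1\le\kappa$. It also gives
$|D^2f(a+th)(h,k)|\le\frac\kappa5e^{\kappa/10}|k|_a$, and integration in
$t$ yields the second.
\end{proof}

Fix a nonincreasing smooth function $\chi_*$ on $[0,\infty)$ that equals
$1$ on $[0,1]$ and $0$ on $[2,\infty)$. On any Euclidean space, put
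$\chi(y):=\chi_*(|y|)$. Then $|\nabla\chi|$ and $\|D^2\chi\|$ are bounded
by an absolute constant. For $m>0$ and $L>1$ with $L^{-m}\le1/2$, define
\begin{equation}\label{eq:phi}
\varphi_{m,L}(y):=\int_1^L\chi(y/t)\,mt^{-m-1}\,dt.
\end{equation}

\begin{lemma}\label{lem:phi}
The function $\varphi=\varphi_{m,L}$ is smooth and has the following
properties.
\begin{itemize}
\item[\rm(i)] $0\le\varphi(y)\le\min\{1,(2/|y|)^m\}$. Moreover,
$\varphi(y)\ge1/2$ if $|y|\le1$, and $\varphi(y)=0$ if $|y|\ge2L$.
\item[\rm(ii)] $|y||\nabla\varphi(y)|\le m\varphi(y)+mL^{-m}$.
\item[\rm(iii)] $(1+|y|)|\nabla\varphi(y)|+|y|\|D^2\varphi(y)\|$ is bounded
by an absolute constant.
\end{itemize}
\end{lemma}

\begin{proof}
The measure $mt^{-m-1}dt$ gives $[u,\infty)$ the mass $u^{-m}$, and
$\chi(y/t)$ vanishes with its derivatives unless $|y|<2t$. This proves (i)
and (iii). Since $\varphi$ is radial and nonincreasing, integration by
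parts gives
$$|y||\nabla\varphi|=-\langle y,\nabla\varphi\rangle
=\int_1^Lmt^{-m}\,\partial_t[\chi(y/t)]\,dt
=mL^{-m}\chi(y/L)-m\chi(y)+m\varphi(y),$$
which implies (ii).
\end{proof}

Second differences survive about $1/\delta$ refinements.

\begin{lemma}\label{lem:iter}
Let $N:=\lceil1/\delta\rceil+1$, $\rho_j:=\lambda^{-j}$ and $f_0:=0$. For
$1\le j\le N$, let $f_j$ be an $(\eta,\lambda)$-refinement of
$f_{j-1}\in\cA(\rho_{j-1})$. Then $\rho_{N-1}\le e^{-1/\delta}$ and, for
$2\le j\le N$ and $z,h\in\R^n$,
$$|\Delta_h^2f_j(z)|\ge\eta\rho_j\quad\Longrightarrow\quad
|\Delta_h^2f_N(z)|\ge\eta\rho_j/4.$$
\end{lemma}

\begin{proof}
The first assertion holds because $\lambda\ge3$. By Definition
\ref{def:adm},
$$\sup\left|f_N-(1-\delta)^{(N-j)/2}f_j\right|
\le\sum_{i\ge j}\frac{\eta\rho_i}{100}\le\frac{\eta\rho_j}{50}.$$
Since $N-j\le1/\delta$ and $\delta\le1/2$, we have
$(1-\delta)^{(N-j)/2}\ge1/2$. Finally, $\frac12-\frac4{50}\ge\frac14$.
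\end{proof}

\section{Heat semigroup estimates and proof of Theorem
\ref{thm:pack}}\label{sec:heat}

Constants in this section depend on $n$ and $Y$. We use the following
Littlewood--Paley--Stein inequality, which for Hilbert spaces is a
consequence of Plancherel's theorem.

\begin{lemma}[\cite{hn}]\label{lem:lps}
If $Y$ has convexity of power type $q$, then every $F\in L^q(\R^n;Y)$
satisfies
$$\int_0^\infty\left\|\tau\Delta e^{\tau\Delta}F\right\|_{L^q(\R^n;Y)}^q
\frac{d\tau}\tau\le C\|F\|_{L^q(\R^n;Y)}^q.$$
\end{lemma}

The same inequality holds with $\sqrt\tau\,\partial_i$ in place of
$\tau\Delta$. Indeed,
$$\partial_ie^{\tau\Delta}F
=-\int_\tau^\infty\partial_ie^{w\Delta/2}\,\Delta e^{w\Delta/2}F\,dw,$$
and $\partial_ie^{w\Delta/2}$ has norm at most $Cw^{-1/2}$ on
$L^q(\R^n;Y)$. Therefore
$$\left\|\sqrt\tau\,\partial_ie^{\tau\Delta}F\right\|_{L^q}
\le C\int_1^\infty w^{-3/2}
\left\|\tau w\Delta e^{\tau w\Delta/2}F\right\|_{L^q}dw,$$
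and Minkowski's inequality applies.

\begin{proof}[Proof of Theorem \ref{thm:pack}]
Let $u(x,t):=e^{t^2\Delta}f(x)$ and
$d(x,t):=t\sum_{i,j}\|\partial_i\partial_ju(x,t)\|_Y$. Since $Y$ is
reflexive, each $\partial_jf$ is a bounded, compactly supported $Y$-valued
function. Consequently,
\begin{equation}\label{eq:d}
\sup d\le C,\qquad\|d\|_{L^q(\mu)}\le C.
\end{equation}
For $\theta\in(0,1]$, put $d_\theta(x,t):=\sup_{z\in B(x,t)}d(z,\theta t)$.
Let $k_s$ be the kernel of $e^{3s^2\Delta/4}$. The semigroup property and
Jensen's inequality give $d(\cdot,s)^q\le2^q\,k_s*d(\cdot,s/2)^q$.
Moreover,
$$\int_{\R^n}\sup_{|w|\le t}k_{\theta t}(x+w)\,dx\le C\theta^{-n}.$$
Integrating in $x$ and then in $t$, we deduce from \eqref{eq:d} that
\begin{equation}\label{eq:dtheta}
\|d_\theta\|_{L^q(\mu)}\le C\theta^{-n/q}.
\end{equation}

Since $\partial_tu=2t\Delta u$, every $z\in B(x,t)$ satisfies
$\|f(z)-u(z,t)\|_Y\le2t\int_0^1d_\theta(x,t)\,d\theta$. On the same ball,
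$u(\cdot,t)$ differs from its first-order Taylor polynomial at $x$ by at
most $t\,d_1(x,t)$. As $d$ is bounded, there is $c=c(n)\in(0,1)$ such that
\begin{equation}\label{eq:window}
\beta_f(x,t)\le d_1(x,t)+2\int_{c\e}^1d_\theta(x,t)\,d\theta+\frac\e2.
\end{equation}
This is an estimate of the type used in \cite{dsyyz}, by a hyperbolic
neighborhood of $(x,t)$ and a small tail. By \eqref{eq:dtheta},
\eqref{eq:window} and the inequalities of Chebyshev and Minkowski,
$$\mu(\mathcal B(f,\e))\le
C\e^{-q}\left(1+\int_{c\e}^1\theta^{-n/q}\,d\theta\right)^q.$$
Evaluating the integral proves the theorem.
\end{proof}

\section{Proofs of Theorems \ref{thm:high} and \ref{thm:fixed} based on
Propositions \ref{prop:high} and \ref{prop:fixed}}\label{sec:main}

Each of the following propositions adds one generation of bumps.

\begin{proposition}\label{prop:high}
There is an absolute constant $L_0>4$ with the following property. Let
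$n\in\mathbb N$, $L\ge L_0$ and
$$\delta:=L^{-n/10},\qquad\Gamma:=n/4,\qquad\eta:=1/L,\qquad\lambda:=L^5.$$
Then every $f\in\cA(\rho)$ has an $(\eta,\lambda)$-refinement $f^*$ such
that each Euclidean ball of radius $\rho$ contains points $z\pm h$ with
$|\Delta_h^2f^*(z)|\ge\eta\rho/\lambda$.
\end{proposition}

For a cube $Q$, let $\frac12Q$ be the concentric closed cube with half the
edge length.

\begin{proposition}\label{prop:fixed}
Let $n\ge2$. There is $c_1=c_1(n)>0$ with the following property. Let $R$
be a sufficiently large integer, depending on $n$, and let
$$\delta:=R^{-n},\qquad\Gamma:=9/5,\qquad\eta:=c_1(\log R)^{-2},\qquad
\lambda\ge R^{4n}.$$
Let $f\in\cA(\rho)$ and $s:=\rho/\lambda$, and let $\mathcal Q$ be a grid of
cubes of edge length $R^{2n}s$. Then $f$ has an $(\eta,\lambda)$-refinement
$f^*$ such that, for each $Q\in\mathcal Q$ and $x\in\frac12Q$, the ball
$B(x,30\sqrt nRs)$ contains points $z\pm h$ with
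$|\Delta_h^2f^*(z)|\ge\eta s$.
\end{proposition}

We postpone their proofs and first deduce the two theorems.

\begin{proof}[Proof of Theorem \ref{thm:high}]
Let $\e_1:=L_0^{-12}$ and $L:=\e^{-1/12}$. Apply Proposition
\ref{prop:high} repeatedly to obtain $f_1,\dots,f_N$ as in Lemma
\ref{lem:iter}, and let $f:=f_N$. Then
$\rho_{N-1}\le\exp(-L^{n/10})=\exp(-\e^{-n/120})$. Given
$t\in[\rho_{N-1},1]$, choose $j\in\{2,\dots,N\}$ with
$\rho_{j-1}\le t\le\rho_{j-2}$. Every ball $B(x,t)$ contains points
$z\pm h$ with $|\Delta_h^2f_j(z)|\ge\eta\rho_j$. Lemma \ref{lem:iter} now
gives
$$\Omega_f(x,t)\ge\frac{\eta\rho_j}{4\rho_{j-2}}=\frac1{4L^{11}}>L^{-12}=\e.
\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Let $J$ be the least integer with $\lambda:=2^J\ge R^{4n}$, and put
$C_1:=30\sqrt n$. For each $\omega\in\{0,\frac12\}^n$, construct
$f_1,\dots,f_N$ by Proposition \ref{prop:fixed}, using at step $j$ the grid
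$$\left\{R^{2n}\rho_j\left(\omega+k+[0,1]^n\right):\ k\in\Z^n\right\}.$$
Denote the last map by $F_\omega$. For any $x$ and $j$, at least one of
these $2^n$ grids has a cube $Q$ with $x\in\frac12Q$. By Lemma
\ref{lem:iter}, for each $x$ and $2\le j\le N$ there are therefore
$\omega$ and $z\pm h\in B(x,C_1R\rho_j)$ with
$|\Delta_h^2F_\omega(z)|\ge\eta\rho_j/4$.

Consider the $1$-Lipschitz map
$$F(x):=(2^nJ)^{-1/2}\left(2^iF_\omega(2^{-i}x)\right)_{\omega,\ 0\le i<J}.$$
The numbers $2^i\rho_j$, with $0\le i<J$ and $2\le j\le N$, are all the
powers of $2$ in $[\rho_N,\rho_1/2]$. If
$t\in[C_1R\rho_N,C_1R\rho_1]$, one of them, say $s$, satisfies
$C_1Rs\le t\le2C_1Rs$. Since $J\le C(n)\log R$, for every $x$ we obtain
$$\Omega_F(x,t)\ge\frac{\eta}{8C_1R\sqrt{2^nJ}}>c_nR^{-1}(\log R)^{-5/2}$$
with a suitable $c_n>0$. Let $t_0:=C_1R\rho_1$ and
$f(x):=t_0^{-1}F(t_0x)$. Then $\Omega_f(x,t)$ obeys the same bound for
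$t\in[\rho_{N-1},1]$, and $\rho_{N-1}\le\exp(-R^n)$.
\end{proof}

\section{Estimates for one corrected bump}\label{sec:local}

Let $f\in\cA(\rho)$. Fix a point $a$, at which coefficients are frozen, and
a center $c$. Write
$$A:=Df(a),\qquad G_0:=A^TA,\qquad g_0:=I-G_0.$$
As $A$ maps $\R^n$ into $\R^{n+1}$, there is a unit vector $\nu$ with
$A^T\nu=0$. Let $b\in C_c^\infty(\R^n,\R^n)$ satisfy $\|Db\|\le C_0$ and
$\|D^2b\|\le C_0$ everywhere. For $s,\eta>0$, define
\begin{equation}\label{eq:v}
v(x):=\eta s\left[\chi(2y)\,\nu-Pb(y)\right],
\end{equation}
where
$$y:=s^{-1}g_0^{1/2}(x-c),\qquad P:=Ag_0^{1/2}(I+\sigma g_0)^{-1}.$$
The first term of \eqref{eq:v} is the bump and the second is its
correction. Since $\|A\|\le1$ and $\sqrt t/(1+\sigma t)\le\sigma^{-1/2}$,
we have
\begin{equation}\label{eq:P}
\|P\|\le\sigma^{-1/2},\qquad
M:=g_0^{-1/2}A^TP=G_0(I+\sigma g_0)^{-1},\qquad\|M\|\le1.
\end{equation}
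In particular, $|v|\le\eta s(1+\sup|b|)$. Constants in this section depend
only on $C_0$, and not on $n$.

\begin{lemma}\label{lem:bump}
There are constants $\eta_0$ and $C$, with $C\eta_0\le1/2$, such that the
following holds. Let $0<\kappa\le\eta\le\eta_0$ and $s\le\eta^2\rho$. Put
$F:=f+v$ and $U:=\{x:|x-a|_a\le\kappa\rho/10\}$.
\begin{itemize}
\item[\rm(i)] On $U$, $(1-C\eta)g_0\le g_F\le(1+C\eta)g_0$. In particular,
$|\tr G_F-\tr G_0|\le C\eta n$.
\item[\rm(ii)] On $U$, the map $F$ satisfies {\rm(A2)} for its own metric
$g_F$, with $s$ in place of $\rho$.
\item[\rm(iii)] On $U$, with $Db$ evaluated at $y$,
$$\Psi(G_F)-\Psi(G_f)\le\frac\eta\sigma
\left[-2\tr(G_0Db)+C\kappa\|Db\|_1+C\eta\|Db\|_2^2\right]
+C\eta^2\mathbf1_{\{|y|\le1\}}.$$
\item[\rm(iv)] If $|z-c|_a\le s/2$, $|h|_a=2s$ and $z\pm h\in U$, then
$\sqrt{1-\delta}\,|\Delta_h^2F(z)|\ge\eta s$.
\end{itemize}
\end{lemma}

\begin{proof}
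Fix $x\in U$, let $\chi_0(y):=\chi(2y)$, and introduce the matrices
\begin{gather*}
\gamma:=g_0^{-1/2}g_f(x)g_0^{-1/2},\qquad E:=[Df(x)-A]g_0^{-1/2},\\
V:=Dv(x)g_0^{-1/2}=\eta\left[\nu(\nabla\chi_0)^T-P\,Db\right],\qquad
T:=g_0^{-1/2}A^TV=-\eta M\,Db.
\end{gather*}
By Lemma \ref{lem:freeze}, $\|\gamma-I\|\le\kappa$ and $\|E\|\le\kappa$. By
\eqref{eq:P}, $\|V\|+\|T\|\le C\eta$. Expanding $G_F=(Df+Dv)^T(Df+Dv)$, we
find that
\begin{equation}\label{eq:H}
H:=g_0^{-1/2}(G_F-G_f)g_0^{-1/2}=T+T^T+E^TV+V^TE+V^TV.
\end{equation}
Thus $\|H\|\le C\eta$. Since $g_0^{-1/2}g_Fg_0^{-1/2}=\gamma-H$, part (i)
follows.

To prove (ii), write $\tilde h:=g_0^{1/2}h$ and $\tilde k:=g_0^{1/2}k$.
Then
\begin{gather*}
D^2v(h,k)=\frac\eta s\left[D^2\chi_0(\tilde h,\tilde k)\,\nu
-P\,D^2b(\tilde h,\tilde k)\right],\\
\langle D^2v(h,k),Ak\rangle
=-\frac\eta s\left\langle M\,D^2b(\tilde h,\tilde k),\tilde k\right\rangle.
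\end{gather*}
Because $\rho^{-1}\le\eta/s$, the first identity and (A2) for $f$ give
$|D^2F(h,k)|\le C\eta s^{-1}|h|_a|k|_a$. Next,
\begin{align*}
\langle\partial_hg_F\,k,k\rangle
&=\langle\partial_hg_f\,k,k\rangle-2\langle D^2f(h,k),V\tilde k\rangle\\
&\quad-2\langle D^2v(h,k),Ak\rangle
-2\langle D^2v(h,k),(E+V)\tilde k\rangle.
\end{align*}
Each of the four terms is at most $C\eta s^{-1}|h|_a|k|_a^2$ in absolute
value. By (i), the norm $|\cdot|_a$ is comparable to the norm defined by
$g_F(x)$. Hence (ii) holds if $\eta_0$ is small.

We turn to (iii). By \eqref{eq:Psi},
$$\Psi(G_F)-\Psi(G_f)=\tr(g_0H)
-\frac1\sigma\log\det\left(I-\gamma^{-1/2}H\gamma^{-1/2}\right).$$
Since $-\log(1-t)\le t+t^2$ for $|t|\le1/2$ and
$\|\gamma^{-1}-I\|\le2\kappa$, this implies
\begin{equation}\label{eq:expand}
\Psi(G_F)-\Psi(G_f)\le\tr\left((g_0+\sigma^{-1}I)H\right)
+\frac C\sigma\left(\kappa\|H\|_1+\|H\|_2^2\right).
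\end{equation}
The matrix $P$ was chosen so that $(g_0+\sigma^{-1}I)M=\sigma^{-1}G_0$.
Hence the terms $T+T^T$ in \eqref{eq:H} contribute exactly
$-2\eta\sigma^{-1}\tr(G_0Db)$ to the trace in \eqref{eq:expand}. It remains
to bound all other terms by a constant multiple of
$$\mathcal R:=\frac{\kappa\eta\|Db\|_1+\eta^2\|Db\|_2^2}\sigma
+\eta^2\mathbf1_{\{|y|\le1\}}.$$
For $i\in\{1,2\}$, \eqref{eq:P} and \eqref{eq:H} give
$$\|V\|_i\le\eta\sigma^{-1/2}\|Db\|_i+C\eta\mathbf1_{\{|y|\le1\}},\qquad
\|H\|_i\le2\eta\|Db\|_i+C\|V\|_i.$$
Using $\kappa\le\eta$ and $\sigma\ge1$, we deduce that
$$\frac{\kappa\|H\|_1+\|H\|_2^2}\sigma+\frac{|\tr(E^TV)|}\sigma
+\tr\left((g_0+\sigma^{-1}I)V^TV\right)\le C\mathcal R.$$

Only the term $2\tr(g_0E^TV)$ is left. Here the bound
$\|P\|\le\sigma^{-1/2}$ is not enough, and we use the identity
$$(Df-A)^TA=(G_f-G_0)-Df^T(Df-A).$$
Together with Lemma \ref{lem:freeze}, it gives
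$\|(Df-A)^TAg_0^{-1/2}\|\le2\kappa$. Now
$$g_0E^TP=g_0^{1/2}\cdot(Df-A)^TAg_0^{-1/2}\cdot g_0(I+\sigma g_0)^{-1},$$
and the last factor has norm at most $1/\sigma$. Therefore
$\|g_0E^TP\|\le2\kappa/\sigma$, and
$$|\tr(g_0E^TV)|\le C\kappa\eta\mathbf1_{\{|y|\le1\}}
+\frac{2\kappa\eta}\sigma\|Db\|_1\le C\mathcal R.$$
This proves (iii).

Finally, in (iv) the function $\chi(2y)$ equals $1$ at $z$ and $0$ at
$z\pm h$. As $P^T\nu=0$, we obtain
$\langle\Delta_h^2v(z),\nu\rangle=-2\eta s$. Since $U$ is convex, (A2) and
Lemma \ref{lem:freeze} give $|\Delta_h^2f(z)|\le8s^2/\rho\le8\eta^2s$. If
$\eta_0\le1/16$, then $|\Delta_h^2F(z)|\ge\frac32\eta s$, and (iv) follows
from $\delta\le1/2$.
\end{proof}

\begin{remark}\label{rem:glue}
Let $v$ be a sum of maps of the form \eqref{eq:v}, with common values of
$s$ and $\eta$, each satisfying the hypotheses of Lemma \ref{lem:bump}.
Assume that their supports are pairwise disjoint and locally finite, and
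that each support lies in the corresponding set $U$. Put $F:=f+v$ and
$f^*:=\sqrt{1-\delta}\,F$. Then $g_F>0$, and $F$ satisfies (A2) with $s$ in
place of $\rho$ on all of $\R^n$. Since
$$g_{f^*}=\delta I+(1-\delta)g_F,$$
we have $g_{f^*}\ge\delta I$ and $g_{f^*}\ge g_F$. Thus $f^*$ satisfies
(A1), and also (A2) with $s$ in place of $\rho$. Outside the supports it
satisfies (A3), by \eqref{eq:p2}. To prove $f^*\in\cA(s)$, it is therefore
enough to check that
\begin{equation}\label{eq:goal}
\Psi((1-\delta)G_F)\le\Gamma\quad\text{on each support}.
\end{equation}
\end{remark}

\section{Proof of Proposition \ref{prop:high}}\label{sec:high}

All constants in this section are absolute, and $L$ exceeds a large
absolute constant. Replacing $f$ by $s^{-1}f(s\,\cdot)$, where
$s=\rho/\lambda$, we may assume that $s=1$ and $\rho=L^5$.

For $a\in\R^n$, let $W_a$ be the span of the eigenvectors of $G_f(a)$ with
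eigenvalue at most $1/2$. Since $\tr G_f(a)\le n/4$ by (A3),
\begin{equation}\label{eq:W}
\dim W_a\ge n/2,\qquad|h|\le\sqrt2\,|h|_a\quad\text{for }h\in W_a.
\end{equation}
Let $\mathcal E_c:=\{x:|x-c|_c\le2L\}$. We first place the bumps.

\begin{lemma}\label{lem:place}
There is a set $Z\subset\R^n$ with the following two properties.
\begin{itemize}
\item[\rm(i)] The ellipsoids $\mathcal E_c$, $c\in Z$, are pairwise disjoint
and locally finite.
\item[\rm(ii)] For each $x\in\R^n$ there are $c\in Z$ and $z\in B(x,4L^4)$
with $|z-c|_c\le1/2$.
\end{itemize}
\end{lemma}

\begin{proof}
Call two points $x,a$ \emph{near} if $|x-a|_a\le3L^4$ or
$|x-a|_x\le3L^4$. By Lemma \ref{lem:freeze} with $\kappa=30/L$, the norms
at two points joined by a chain of at most four near pairs agree up to the
factor $1.1$. Consider the symmetric convex bodies
$$K_a:=\left\{u+w:\ |u|\le L^4,\ |w|_a\le1/10\right\}.$$
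Every point of $a+K_a$ is near $a$. Choose a maximal set $\mathcal P$ for
which the bodies $a+K_a$, $a\in\mathcal P$, are disjoint. This set is
uniformly discrete. For any $x$, the body $x+K_x$ meets some $a+K_a$ with
$a\in\mathcal P$. Then $K_x\subset1.1K_a$, and hence
\begin{equation}\label{eq:cover}
x\in a+3K_a.
\end{equation}

Enumerate $\mathcal P$. For each $a\in\mathcal P$ in turn, we choose $c_a$ in
the disc $D_a:=(a+W_a)\cap B(a,L^4)$ so that $\mathcal E_{c_a}$ misses all
earlier ellipsoids. To see that this is possible, say that an earlier point
$a'$ \emph{excludes} $c\in D_a$ if $\mathcal E_c$ meets
$\mathcal E_{c_{a'}}$. In that case $a$, $c$, a common point of the two
ellipsoids, $c_{a'}$ and $a'$ form a chain of near pairs. It follows that
\begin{equation}\label{eq:excl}
|c-c_{a'}|_a\le5L,\qquad a'-a\in50LK_a,\qquad\tfrac12K_a\subset K_{a'}.
\end{equation}
For the points $a'$ that exclude some point of $D_a$, the bodies
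$a'+\frac12K_a$ are thus disjoint and contained in $a+51LK_a$. Comparing
volumes, there are at most $(102L)^n$ such points.

By \eqref{eq:W} and \eqref{eq:excl}, the part of $D_a$ excluded by a single
$a'$ has Euclidean diameter at most $15L$. Its relative measure in $D_a$ is
at most $(15L^{-3})^{\dim W_a}\le(15L^{-3})^{n/2}$. The whole excluded part
therefore has relative measure at most
$$(102L)^n\left(15L^{-3}\right)^{n/2}
=\left(\frac{15\cdot102^2}L\right)^{n/2}<1,$$
so $c_a$ can be chosen.

Let $Z:=\{c_a:a\in\mathcal P\}$. Local finiteness follows from
$\mathcal E_c\subset B(c,2L\delta^{-1/2})$. Given $x$, use \eqref{eq:cover}
to write $x=a+u+w$ with $|u|\le3L^4$ and $|w|_a\le3/10$. Then $c:=c_a$ and
$z:=c+w$ satisfy (ii).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
Let $m:=n/10$, so that $\delta=L^{-m}\le1/2$ and $\sigma=10m\log L$. Put
$$\varphi:=\varphi_{m,L},\qquad b(y):=\varphi(y)y.$$
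By Lemma \ref{lem:phi}(iii), $\|Db\|$ and $\|D^2b\|$ are bounded by an
absolute constant. For $c\in Z$, let $v_c$ be given by \eqref{eq:v} with
$a=c$, and take $\kappa:=\eta$. Then $v_c$ is supported in
$\mathcal E_c\subset U$, and the hypotheses of Lemma \ref{lem:bump} hold. Let
$v:=\sum_{c\in Z}v_c$, and define $F$ and $f^*$ as in Remark
\ref{rem:glue}. We have $|v|\le\eta(1+2L)\le\eta\rho/100$. We now verify
\eqref{eq:goal} on $\mathcal E_c$.

{\bf Case 1:} $\tr G_0\le n/5$. By \eqref{eq:p1} and Lemma
\ref{lem:bump}(i),
$$\Psi((1-\delta)G_F)\le\frac{11}{10}\left(\frac n5+C\eta n\right)
\le\frac n4.$$

{\bf Case 2:} $\tr G_0>n/5=2m$. Since $Db=\varphi I+y(\nabla\varphi)^T$ and
$\|G_0\|\le1$, Lemma \ref{lem:phi}(ii) yields
\begin{gather*}
\tr(G_0Db)\ge\varphi\tr G_0-|y||\nabla\varphi|\ge m\varphi-m\delta,\\
\|Db\|_1\le n\varphi+|y||\nabla\varphi|\le11m\varphi+m\delta.
\end{gather*}
Also, $\|Db\|_2^2\le\|Db\|\,\|Db\|_1\le C\|Db\|_1$ and
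$\mathbf1_{\{|y|\le1\}}\le2\varphi$. Lemma \ref{lem:bump}(iii) therefore
gives
$$\Psi(G_F)-\Psi(G_f)\le\frac\eta{10\log L}
\left[(-2+C\eta\log L)\varphi+(2+C\eta)\delta\right]\le\frac\delta4,$$
because $\eta=1/L$ and $L$ is large. By \eqref{eq:p2} and (A3) for $f$,
$$\Psi((1-\delta)G_F)\le(1-\delta)\,\frac{n+\delta}4\le\frac n4.$$

Thus $f^*$ is an $(\eta,\lambda)$-refinement of $f$. Given $x$, take $c$
and $z$ from Lemma \ref{lem:place}(ii), and take $h\in W_c$ with $|h|_c=2$.
Then $|h|\le3$ by \eqref{eq:W}, so the points $z\pm h$ lie in
$B(x,\rho)\cap\mathcal E_c$. Lemma \ref{lem:bump}(iv) gives
$|\Delta_h^2f^*(z)|\ge\eta=\eta\rho/\lambda$.
\end{proof}

\section{Proof of Proposition \ref{prop:fixed}}\label{sec:fixed}

To reach the exact exponent, we spread the cost of a bump along two
directions only. The supports are then thin plates, which can be packed
efficiently. Constants in this section depend only on $n$. We take
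$\kappa:=\delta$, choose $c_1$ small, and then take $R$ large.

Fix $Q\in\mathcal Q$, and let $a$ be its center. Since
$\sqrt nR^{2n}s\le\delta\rho/10$, the cube $Q$ lies in the set $U$ of Lemma
\ref{lem:bump}. Also, $\kappa\le\eta$ and $s\le\eta^2\rho$. We use
coordinates in an orthonormal eigenbasis $e_1,\dots,e_n$ of $G_0=G_f(a)$,
with eigenvalues $G_1\ge\dots\ge G_n$, and write $g_i:=1-G_i$ for
$1\le i\le n$. By (A1) and $\tr G_0\le9/5$,
\begin{equation}\label{eq:eig}
g_1\ge\delta,\qquad g_i\ge1/10\quad\text{for }i\ge2.
\end{equation}

\medskip
{\bf Step 1. The correction.} If $\tr G_0\le3/2$, let $b:=0$. Otherwise
$G_2\ge1/(2n)$. In that case put
$$m:=2-\frac1{\log R},\qquad L:=2\sqrt{g_1/\delta}\in[2,2R^{n/2}].$$
Then $m\ge1$ and $L^{-m}\le1/2$, and
\begin{equation}\label{eq:Lm}
L^{2-m}\le C,\qquad L^{-m}\le C\delta/g_1.
\end{equation}
Write $y=(y',y'')\in\R^2\times\R^{n-2}$. Let $\varphi:=\varphi_{m,L}(y')$
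and $\zeta:=\chi(y'')$, with $\zeta:=1$ if $n=2$. Define
$$b(y):=\zeta^2\varphi\cdot\left(\frac{G_2}{G_1}\,y_1e_1+y_2e_2\right).$$
By Lemma \ref{lem:phi}(i) and \eqref{eq:Lm}, we have $|y'|\varphi\le2$ and
$|y'|^2\varphi\le C$. With Lemma \ref{lem:phi}(iii), the first bound shows
that $|b|\le2$ and $\|Db\|+\|D^2b\|\le C$. With Lemma \ref{lem:phi}(ii),
the second gives
\begin{equation}\label{eq:Db}
\|Db\|_2^2\le C\zeta^4\left(\varphi+|y'||\nabla\varphi|\right)^2
+C\zeta^2|y'|^2\varphi^2\le C\zeta^2\varphi+CL^{-m}.
\end{equation}
The same lemma yields
\begin{equation}\label{eq:div}
\tr(G_0Db)=G_2\,\zeta^2\left(2\varphi+\langle y',\nabla\varphi\rangle\right)
\ge\frac{\zeta^2\varphi}{2n\log R}-2L^{-m}.
\end{equation}

For both choices of $b$, let $v_c$ be the map \eqref{eq:v} with center $c$.
By \eqref{eq:eig} and $g_2\ge g_1$, it is supported in $c+\Pi$, where
$$\Pi:=\left[-4R^{n/2}s,\,4R^{n/2}s\right]^2\times[-7s,7s]^{n-2}.$$

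\medskip
{\bf Step 2. The centers.} Let $K:=\lfloor R^{n/2-1}\rfloor$. Then
$K\ge R^{n/2-1}/2$ and $K^2\le R^{n-2}$, so there is a surjection
$\Theta:(\Z/R\Z)^{n-2}\to(\Z/K\Z)^2$. For $n=2$, both sets are singletons.
Consider the points
$$c=a+20s\,(Ri,k),\qquad k\in\Z^{n-2},\quad i\in\Z^2,\quad
i\equiv\Theta(k)\pmod K.$$
If two of them have different $k$, they differ by at least $20s$ in one of
the last $n-2$ coordinates. If they are distinct and have the same $k$,
they differ by at least $20RKs\ge10R^{n/2}s$ in one of the first two
coordinates. Hence the plates $c+\Pi$ are disjoint.

Every $x\in\R^n$ is within $20\sqrt nRs$ of one of these points. Indeed,
first choose $i$ to match the first two coordinates of $x$ up to $10Rs$.
Any block of $R\times\dots\times R$ consecutive values of $k$ then contains
a solution of $\Theta(k)\equiv i$.

Keep the centers for which $c+\Pi$ lies in the interior of $Q$. Since $Q$
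has edge length $R^{2n}s$, these include all centers within $20\sqrt nRs$
of $\frac12Q$. Let $v$ be the sum of the maps $v_c$ over all retained
centers in all cubes of $\mathcal Q$. Then $|v|\le3\eta s\le\eta\rho/100$.
Define $F$ and $f^*$ as in Remark \ref{rem:glue}.

\medskip
{\bf Step 3. The potential.} We verify \eqref{eq:goal} on a plate in $Q$.
If $\tr G_0\le3/2$, then \eqref{eq:p1} and Lemma \ref{lem:bump}(i) give
$$\Psi((1-\delta)G_F)\le\tfrac{11}{10}\left(\tfrac32+C\eta\right)
\le\tfrac95.$$
Assume now that $\tr G_0>3/2$. Insert \eqref{eq:Lm}, \eqref{eq:Db} and
\eqref{eq:div} into Lemma \ref{lem:bump}(iii). Since
$\mathbf1_{\{|y|\le1\}}\le2\zeta^2\varphi$ and
$\kappa\|Db\|_1\le C\delta$, we obtain
$$\Psi(G_F)-\Psi(G_f)\le\frac\eta\sigma
\left[\left(-\frac1{n\log R}+C\eta\sigma\right)\zeta^2\varphi
+\frac{C\delta}{g_1}\right].$$
Here $\eta\sigma=10nc_1/\log R$. If $c_1$ is small, the coefficient of
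$\zeta^2\varphi$ is negative, and so
\begin{equation}\label{eq:leak}
\Psi(G_F)\le\frac95+\frac{C\eta\delta}{\sigma g_1}.
\end{equation}
By Lemma \ref{lem:bump}(i), $1-\|G_F\|\le2g_1$ and
$\|G_F\|\ge n^{-1}\tr G_F\ge1/n$. As $\delta\le g_1$, inequality
\eqref{eq:p3} gives
$$\Psi((1-\delta)G_F)\le\Psi(G_F)
-\frac1\sigma\log\left(1+\frac\delta{2ng_1}\right)
\le\Psi(G_F)-\frac\delta{4n\sigma g_1}.$$
For large $R$ we have $C\eta\le1/(4n)$, and \eqref{eq:goal} follows from
\eqref{eq:leak}. Thus $f^*$ is an $(\eta,\lambda)$-refinement of $f$.

Finally, let $x\in\frac12Q$. Choose a retained center $z$ with
$|z-x|\le20\sqrt nRs$, and let $h:=2s\,g_2^{-1/2}e_2$. Then $|h|_a=2s$ and
$|h|\le7s$, so $z\pm h$ lie in both $z+\Pi$ and $B(x,30\sqrt nRs)$. Lemma
\ref{lem:bump}(iv) gives $|\Delta_h^2f^*(z)|\ge\eta s$, as required.\qed

\section{Applications to specific spaces}\label{sec:appl}

We use two classical theorems. By John's theorem, an $n$-dimensional normed
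space $X$ can be identified with $\R^n$ so that
$|x|\le\|x\|_X\le\sqrt n\,|x|$. By Dvoretzky's theorem, for every
infinite-dimensional Banach space $Y$ and every $d\in\mathbb N$ there is a
linear map $\iota:\R^d\to Y$ with $\frac12|w|\le\|\iota w\|_Y\le|w|$.

\begin{lemma}\label{lem:transfer}
Let $Y$ be infinite-dimensional, and let $\pi:X\to\R^k$ be a linear map
with $B(0,1/D)\subset\pi(B_X)\subset B(0,1)$. Suppose that $r\in(0,1)$ and
that some $1$-Lipschitz map $f:\R^k\to\R^d$ satisfies
$\R^k\times[r,1]\subset S(f,8D\e)$. Then $r^{X\to Y}(\e)\le r$.
\end{lemma}

\begin{proof}
The map $\tilde f(x):=D^{-1}\iota f(D\pi x)$ is $1$-Lipschitz from $X$ to
$Y$. Let $x\in X$ and $t\in[r,1]$. There are $z\pm h\in B(D\pi x,t)$ with
$|\Delta_h^2f(z)|>8D\e t$. These two points have preimages under $D\pi$ in
$x+tB_X$, and the midpoint of the preimages is mapped to $z$. The
corresponding second difference of $\tilde f$ has norm greater than
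$4\e t$. Hence \eqref{eq:approx} fails for $\tilde f$ and every affine
$\Lambda$.
\end{proof}

\subsection{Spaces of large dimension}

\begin{proof}[Proof of Theorem \ref{thm:1}]
Let $\e_0:=\min\{\e_1^2,1/256\}$. In case (i), the dual exponent $p'$ lies
in $[1,2]$. By \cite{flm}, $\ell_{p'}^n$ has a subspace of dimension
$k\ge c_0n$ that is $2$-isomorphic to $\ell_2^k$, where $c_0\in(0,1]$ is
absolute. Duality gives a map $\pi$ as in Lemma \ref{lem:transfer} with
$D=2$. In case (ii), John's theorem gives such a map with $k=n$ and
$D=\sqrt n$.

In both cases $8D\e\le\sqrt\e\le\e_1$. Apply Theorem \ref{thm:high} on
$\R^k$ with $\sqrt\e$ in place of $\e$. Lemma \ref{lem:transfer} then
yields $r^{X\to Y}(\e)\le\exp(-\e^{-k/240})$, so we may take
$c:=c_0/240$.
\end{proof}

\begin{remark}
If $f$ is the map of Theorem \ref{thm:high}, then
$x\mapsto x+\frac12f(x_1,\dots,x_n)$ is a $2$-bi-Lipschitz diffeomorphism of
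$\R^{n+1}$ whose bad set at level $\e/2$ contains the corresponding slab.
Doubly exponential scales are therefore needed even for bi-Lipschitz
self-maps of Euclidean space.
\end{remark}

\subsection{Uniformly convex targets}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Identify $X$ with $\R^n$ as in John's theorem, and let
$R:=\lceil\e^{-1}(\log\frac1\e)^{-3}\rceil$. For small $\e$, we have
$c_nR^{-1}(\log R)^{-5/2}\ge8\sqrt n\,\e$. Since $n\ge q\ge2$, Theorem
\ref{thm:fixed} and Lemma \ref{lem:transfer} give
$r^{X\to Y}(\e)\le\exp(-R^n)$. This is the first inequality.

For the second, let $f:B_X\to Y$ be $1$-Lipschitz. We may assume that
$f(0)=0$. For $\|x\|_X>1$, set
$f(x):=\max\{2-\|x\|_X,0\}\,f(x/\|x\|_X)$. The extension is $3$-Lipschitz on
$X$, so Theorem \ref{thm:pack} applies to $f/\sqrt n$. Suppose that
$r\in(0,1/2)$ and that \eqref{eq:approx} fails on all balls in $B_X$ of
radius at least $r$. Since $x+tB_X\subset B(x,t)$, the set
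$\frac12B_X\times[r,\frac12]$ is contained in $\mathcal B(f,\e/2)$.
Therefore
\begin{equation}\label{eq:last}
\log\frac1{2r}\le
C\,\mu\left(\mathcal B\left(\frac f{\sqrt n},\frac\e{2\sqrt n}\right)\right),
\end{equation}
and Theorem \ref{thm:pack} gives the required bound.
\end{proof}

\subsection{The sequence spaces $\ell_p$}

For these targets we obtain the exponent in every dimension.

\begin{corollary}
For every $p\in(1,\infty)$ and every normed space $X$ of dimension
$n\in\mathbb N$,
$$\lim_{\e\to0}\frac{\log\log\left(1/r^{X\to\ell_p}(\e)\right)}{\log(1/\e)}
=\max\{n,p,2\}.$$
\end{corollary}

\begin{proof}
The space $\ell_p$ has convexity of power type $q:=\max\{p,2\}$. If
$n\ge q$, apply Theorem \ref{thm:2}. Let $n<q$. The proof of
\eqref{eq:last} did not use $n\ge q$, so Theorem \ref{thm:pack} gives
$\log(1/r^{X\to\ell_p}(\e))\le C\e^{-q}$.

The reverse bound is given by the known one-variable example (compare
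\cite{ln}). Take a functional $x^*$ of norm one on $X$ and define the
$1$-Lipschitz map
$$f(x):=N^{-1/q}\left(2^{-j}\sin\left(2^jx^*(x)\right)\right)_{j=1}^N
\in\ell_q^N.$$
If $2^{4-N}\le t\le1$, choose $j\le N$ with $16\le2^jt\le32$. On any ball
of radius $t$, the $j$-th coordinate of $f$ has a second difference of size
$4\cdot2^{-j}N^{-1/q}\ge tN^{-1/q}/8$. The space $\ell_q^N$ embeds into
$\ell_p$ with distortion at most $2$. Taking $N$ to be a small multiple of
$\e^{-q}$, we obtain $\log(1/r^{X\to\ell_p}(\e))\ge c\e^{-q}$ for small
$\e$.
\end{proof}

\end{document}
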